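# Epimorphisms of knot groups can increase the bridge number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kitano and Suzuki asked whether an epimorphism of knot groups $G(K)\to G(K')$ forces $b(K)\ge b(K')$, where $b$ is the bridge number. We show that it does not: prime knots of bridge number at most four have groups mapping onto the groups of prime knots of arbitrarily large bridge number. For meridian-preserving epimorphisms, we show that the question is equivalent to the meridional rank conjecture. We also disprove the corresponding inequalities for the crossing number and the braid index.

## 1. Introduction

For a knot $K\subset S^3$, let $G(K)$ be its group, $b(K)$ its bridge number, $c(K)$ its crossing number and $\operatorname{braid}(K)$ its braid index. Write $K\ge K'$ if there is an epimorphism $G(K)\to G(K')$. This is a partial order on prime knots, taken up to mirror image. An epimorphism is *meridional* if it sends a meridian to a meridian.

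**Problem** (Kitano–Suzuki [KS, §6, Problem (4)]). Does $K\ge K'$ imply $b(K)\ge b(K')$?

### Previous results

The results known to us all support monotonicity.

* If $K$ is a 2-bridge knot and $K\ge K'$, then $K'$ is 2-bridge or trivial. This is due to Boileau–Boyer–Reid–Wang [BBReW] for hyperbolic $K$, and to Silver–Whitten [SW], who treated all torus knots.
* For 2-bridge $K$ and $K'\ne K$, Suzuki [Su] proved $c(K)\ge 3c(K')$. Suzuki and Tran [ST] proved $\operatorname{braid}(K)\ge 3\operatorname{braid}(K')-4$.
* The bridge and crossing number inequalities hold for meridional epimorphisms between prime knots with at most 11 crossings [HKMS].
* For arbitrary $K$, Agol and Liu [AL] proved that $G(K)$ maps onto only finitely many knot groups. In 2026, Sánchez-Peralta [SP] proved that the genus cannot increase under any epimorphism.

Even for degree one maps, the behaviour of the bridge number is described in [BBRoW, §1.2] as largely unknown.

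### New results

Our main theorem shows that $b(K')$ is not bounded by any function of $b(K)$.

**Theorem A.** *For every $N$ there are prime knots $K\ge K'$ with*
$$b(K)\le 4\qquad\text{and}\qquad b(K')\ge N .$$
*Moreover, $G(K')$ is generated by three conjugate elements.*

The meridional rank conjecture of Cappell and Shaneson [Ki, Problem 1.11] says that $G(K)$ cannot be generated by fewer than $b(K)$ meridians.

**Theorem B.** *The inequality $b(K)\ge b(K')$ holds for all meridional epimorphisms of knot groups $G(K)\to G(K')$ if and only if the meridional rank conjecture is true.*

The same construction answers the crossing number question [KS, §6, Problem (3)] in the negative.

**Theorem C.** *For all large $p$ there are prime knots $K_p\ge K_p'$ with $c(K_p)=O(p^2)$ and $c(K_p')\ge p^3$.*

For the braid index, a short argument from known ingredients gives counterexamples of degree one.

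**Theorem D.** *For all large $p$ there are prime knots $K_p\ge K'_p$, with the epimorphism induced by a degree one map of exteriors, such that $\operatorname{braid}(K_p)\le 2p+1$ and $\operatorname{braid}(K'_p)\ge p^2-O(p)$.*

We do not decide whether $4$ can be replaced by $3$ in Theorem A. It cannot be replaced by $2$. We also do not decide the crossing number question for meridional epimorphisms.

### Method

Suzuki [Su] presents the source of an epimorphism by an explicit continued fraction, using the Ohtsuki–Riley–Sakuma construction [ORS], and reads its crossing number from that fraction. In that construction, braid blocks carry the meridians to levels where twists can be inserted without disturbing the homomorphism.

Section 2 builds plats with a similar feature for any group generated by finitely many conjugate elements. The result is a quantitative form of the realization theorem of González-Acuña [GA] and Johnson [Jo], in which one moving pair of strands replaces all of Johnson's bands.

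We then find knot groups that are much cheaper to generate from a non-meridional conjugacy class. Cha and Suzuki [CS] generated twist knot groups by three non-meridional conjugates $y,\ aya^{-1},\ a^{-1}ya$. We obtain generators of this shape for knots of unbounded bridge number.

## 2. Labelled plats

We read diagrams from bottom to top, and braid words from left to right. A *labelling* by a group $G$ assigns elements of $G$ to the strands at each regular level, subject to two rules.

* The crossing $\sigma_i$ changes the labels $(g,h)$ in positions $i,i+1$ to $(h,h^{-1}gh)$.
* The two labels at a cup or cap are inverse to each other.

By the Wirtinger presentation, a labelling of a knot diagram defines a homomorphism $G(K)\to G$, and every label is the image of a meridian. The product of the labels is the same at every level.

Let $x_1,\dots,x_n$ be a list of generators of $G$. An *itinerary* is a finite sequence of steps applied to a variable $z\in G$, starting from any value. Each step has a position $i\in\{1,\dots,n\}$ and is one of the following:

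* a *turn*, which replaces $z$ by $x_i^{-1}zx_i$ or by $x_izx_i^{-1}$;
* a *stop*, which is allowed only when $z=x_i$, and leaves $z$ unchanged.

We require exactly one stop at each position. If the positions are $i_1,\dots,i_k$, the *length* is $k+\sum_j|i_{j+1}-i_j|$. An itinerary exists whenever the $x_i$ are all conjugate in $G$, since the conjugating elements are words in the $x_i$.

**Proposition 2.1.** *Let $G$ be a noncyclic group with generators $x_1,\dots,x_n$ that admit an itinerary of length $L$. Then there is a prime knot $K$ with*
$$b(K)\le n+1,\qquad c(K)\le 12L,$$
*and an epimorphism $G(K)\to G$ sending a meridian to $x_1$.*

**Proof.** *Construction.* Take $n$ pairs of strands labelled $(x_1,x_1^{-1}),\dots,(x_n,x_n^{-1})$. Add a *moving pair* labelled $(z,z^{-1})$. The crossing rule gives the following local moves.

1. The braid $\sigma_2\sigma_1\sigma_3\sigma_2$ takes $(g,g^{-1},h,h^{-1})$ to $(h,h^{-1},g,g^{-1})$.
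2. The pure braid $(\sigma_2\sigma_1^2\sigma_2)^{\pm1}$ takes $(z,z^{-1},x)$ to $(z',z'^{-1},x)$, where $z'=x^{\mp1}zx^{\pm1}$.
3. For every $e\in\mathbb Z$, the braid $\sigma_2\sigma_1^e\sigma_2^{-1}$ fixes $(x,x^{-1},x)$.

To perform a step at position $i$, use move 1 to bring the moving pair immediately to the left of the $i$th pair. Then use move 2 for a turn, or move 3 for a stop.

Start with the moving pair in place for the first step, and make three passes.

* Perform the itinerary, with $e\in\{1,-1\}$ at each stop.
* Undo the itinerary, omitting the stops.
* Perform it again, with $e\in\{0,2\}$ at each stop.

Close the resulting braid with $n+1$ cups and $n+1$ caps. This gives a labelled plat with $n+1$ maxima and at most $12L$ crossings. Every $x_i$ occurs as a label.

If we set all $2n$ exponents $e$ equal to zero, we get a link $C_0\cup\dots\cup C_n$. Here $C_0$ comes from the moving pair and $C_i$ from the $i$th pair. Each component has one maximum, so it is unknotted. The odd exponent at position $i$ merges $C_i$ with the component containing $C_0$, and even exponents do not change the connectivity. Hence every permitted choice of exponents gives a knot $K$ with the required epimorphism and bounds.

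*Primeness.* Remove from $S^3$ small open balls around the $2n$ twist boxes $\sigma_1^e$. Call the resulting manifold $Z$. Let $\widetilde Z$ be its double cover branched along the remaining tangle. We claim that $\widetilde Z$ is irreducible.

Otherwise, the equivariant sphere theorem for involutions [KT] gives a sphere in $\widetilde Z$ that bounds no ball, and that is either disjoint from its image or invariant and transverse to the fixed set. Since $S^3$ contains no projective plane, its image is a sphere $F\subset Z$ meeting the tangle in zero or two points.

The union of the tangle and the removed balls is connected. So if $F$ misses the tangle, it bounds a ball in $Z$ missing the tangle. This ball lifts, a contradiction.

Suppose $F$ meets the tangle twice. The circle $C_0$ passes through all $2n$ balls and orders them cyclically. Each other $C_i$ passes through two balls that are antipodal in this order. If there were balls on both sides of $F$, both intersection points would lie on $C_0$. The balls on one side would then form a proper nonempty cyclic interval invariant under the antipodal map, which is impossible.

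So $F$ bounds a ball in $Z$ meeting the tangle in one arc. This arc is unknotted, because it lies on an unknotted circle $C_i$. The branched cover of the ball is therefore a ball. This contradiction proves the claim.

Restoring a twist box corresponds to Dehn filling a boundary torus of $\widetilde Z$. The two permitted exponents give slopes at distance $2$. Gordon and Luecke [GL] proved that two slopes on a torus boundary component of an orientable irreducible 3-manifold have distance at most $1$ if both fillings are reducible. We can therefore choose the exponents one at a time so that the manifold stays irreducible.

The double branched cover of $K$ is then irreducible. A nontrivial knot does not have double branched cover $S^3$ [Wa], so $K$ is not composite. It is nontrivial because $G$ is not cyclic. ∎

**Proof of Theorem B.** The group $G(K)$ is generated by $b(K)$ meridians. A meridional epimorphism sends them to meridians generating $G(K')$, so the conjecture implies $b(K)\ge b(K')$.

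Conversely, suppose $G(J)$ is generated by $k<b(J)$ meridians. We may orient them coherently, and conjugate them so that one is a prescribed meridian. Then $G(J\#J)$ is generated by $2k-1$ conjugate meridians. Proposition 2.1 gives a meridional epimorphism $G(K)\to G(J\#J)$ with $b(K)\le 2k$. By Schubert's formula [Sc], $b(J\#J)=2b(J)-1\ge 2k+1$. ∎

## 3. Proof of Theorem A

By Proposition 2.1, it suffices to prove the following.

**Proposition 3.1.** *For every $p\ge2$ there is a prime knot $K'$ with $b(K')\ge 2p$ whose group is generated by three conjugate elements.*

The knot $K'$ will be a band sum of an unknot and a twisted Whitehead double of a torus knot. These doubles are among the tunnel number one satellites of Morimoto and Sakuma [MS].

### 3.1. A lower bound for bridge numbers

Let $H\subset S^3$ be a genus two handlebody whose exterior is a handlebody. In this subsection, *disc* means an isotopy class of nonseparating properly embedded discs in $H$. For a disc $\tau$, let $K_\tau$ be the core of the solid torus obtained by cutting $H$ along $\tau$. The disc is *primitive* if $K_\tau$ is trivial.

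We use the following results of Cho and McCullough; see [CM1] and [CM2, §1].

* The pairs and triples of distinct disjoint discs are the vertices of a tree, with edges given by inclusion.
* The vertices consisting of primitive discs span a subtree $\mathcal T_0$. Every primitive disc occurs in one of them.
* The vertices containing a given disc $\tau$ span a subtree $\mathcal T_\tau$. If $\tau$ is not primitive, the vertex of $\mathcal T_\tau$ nearest to $\mathcal T_0$ is a triple $\{\lambda,\rho,\tau\}$, called the *principal vertex* of $\tau$.

For the principal vertex, [CM2, Lemma 4.2] states that
$$b(K_\tau)\ge b(K_\lambda)+b(K_\rho)-1. \tag{1}$$
This is a consequence of the tunnel levelling theorem of Goda, Scharlemann and Thompson [GST].

**Lemma 3.2.** *Let $\lambda,\rho$ be distinct disjoint discs with $K_\rho$ nontrivial. With at most one exception, every disc $\tau$ that completes them to a triple satisfies $b(K_\tau)\ge b(K_\rho)$.*

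**Proof.** The vertex $v=\{\lambda,\rho\}$ is not in $\mathcal T_0$, so exactly one of its neighbours lies on the path from $v$ to $\mathcal T_0$. Let $v\cup\{\tau\}$ be any other neighbour. The subtree $\mathcal T_\tau$ contains this neighbour but not $v$. Hence $v$ separates $\mathcal T_\tau$ from $\mathcal T_0$. It follows that $\tau$ is not primitive and that $v\cup\{\tau\}$ is its principal vertex. Now apply (1). ∎

### 3.2. Two words in the Whitehead link

We use the standard pillowcase description of 2-bridge links, as in [ORS]. Let $S$ be the quotient of the $(\xi,\eta)$-plane by the group generated by the $\pi$-rotations about integer points. Write $S^3=B_+\cup_S B_-$.

The lines $\xi\in\mathbb Z$ project to two arcs, which we push into $B_+$. The lines $3\xi-8\eta\in\mathbb Z$ project to two arcs, which we push into $B_-$. The result is the Whitehead link $M\cup P$, where $M$ contains the arc with $\xi$ even.

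Let $X_0$ be the exterior in $B_+$ of the two upper arcs, and let $A_M,A_P\subset\partial X_0$ be the tubes around them. The two bridge discs cut $X_0$ into a ball. Thus $\pi_1X_0$ is free on a meridian $h$ of $M$ and a meridian $a$ of $P$.

A path in $S$ spells a word as follows. On crossing $\xi=k$ from left to right at height $\eta$, it records $h$ if $k$ is even and $a$ if $k$ is odd, with exponent $(-1)^{\lfloor\eta\rfloor}$.

Let $s$ be the circle in $S$ covered by the line $3\xi-8\eta=\frac12$. It cuts $\partial X_0$ into once-punctured tori $\Sigma_M\supset A_M$ and $\Sigma_P\supset A_P$. The link exterior is $X_0\cup Q$, where $Q$ is a 2-handle attached along $s$.

The segment from $(0,0)$ to $(3,1)$ gives an embedded arc $\alpha$ from $\partial A_M$ to $\partial A_P$. Along it, $3\xi-8\eta$ increases from $0$ to $1$, so $\alpha$ meets $s$ once. It spells $ah$. Put the base point at the start of $\alpha$. The loop that follows $\alpha$, circles $A_P$ and returns along $\alpha$ represents
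$$(ah)\,a^{\pm1}(ah)^{-1}=(aha^{-1})\,a^{\pm1}\,(aha^{-1})^{-1}. \tag{2}$$

The segment from $(0,0)$ to $(8,3)$ gives an arc in $\Sigma_M$ joining the two ends of $A_M$. It spells
$$\ell=aha^{-1}h^{-1}a^{-1}ha=(aha^{-1})\,h^{-1}\,(a^{-1}ha). \tag{3}$$
Hence the image of $\pi_1\Sigma_M$ in $\pi_1X_0$ is generated by $h$ and $\ell$.

### 3.3. The handlebody

Let $T$ be the $(p,p+1)$ torus knot. Its exterior $E(T)$ is the union of two solid tori $Y$ and $U$ along an annulus. The core of the annulus $Y\cap\partial E(T)$ winds $p+1$ times around $Y$ and meets a meridian of $T$ once.

The exterior $V$ of the unknot $M$ is a solid torus containing $P$. The core of $A_M\subset\partial V$ meets a meridian of $V$ once. We may therefore glue $V$ to $E(T)$ so that $A_M$ is identified with $Y\cap\partial E(T)$ and a meridian of $V$ is identified with a meridian of $T$.

The result is $S^3$, and $P$ becomes a twisted Whitehead double $K_0$ of $T$. By Schubert [Sc], $b(T)=p$, and the bridge number of a satellite is at least its wrapping number times the bridge number of its companion. So
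$$b(K_0)\ge 2p. \tag{4}$$

Now write $S^3=X\cup H$, where
$$X=X_0\cup_{A_M}Y,\qquad H=N(P)\cup Q\cup U .$$
The handle $Q$ meets each of the disjoint solid tori $N(P)$ and $U$ in one disc. So $H$ is a genus two handlebody, and $s$ bounds a separating disc in $H$.

By van Kampen's theorem,
$$\pi_1X=\langle a,h,y\mid h=y^{p+1}\rangle,$$
which is free on $a$ and $y$. The manifold $X\subset S^3$ has connected boundary, so it is irreducible. Hence it is also a handlebody.

The curve $s$ cuts $\partial H$ into $\Sigma_P$ and a once-punctured torus $\Sigma_U\subset\partial U$. We have $\Sigma_U\subset\Sigma_M\cup Y$, so the image of $\pi_1\Sigma_U$ in $\pi_1X$ lies in $\langle \ell,y\rangle$. By (3), this image lies in
$$B=\langle\, y,\ aya^{-1},\ a^{-1}ya\,\rangle. \tag{5}$$

### 3.4. Proof of Proposition 3.1

Let $\rho$ be a meridian disc of $U$ with boundary in $\Sigma_U$. Let $\lambda$ be the meridian disc of $N(P)$ bounded by the circle of $\partial A_P$ on which $\alpha$ ends. Then $K_\rho=K_0$.

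Extend $\alpha\cap\Sigma_P$ inside $\Sigma_U$ to an embedded arc from $\partial\lambda$ to $\partial\rho$ whose interior misses both curves. Let $\tau_0$ be the band sum of $\lambda$ and $\rho$ along this arc. Let $\tau_j$ be the band sum along the image of the arc under the $j$th power of the Dehn twist about $s$. We take this twist to be supported in $\Sigma_U$.

The class of $\partial\tau_j$ in $H_1(\partial H)$ is $\pm[\partial\lambda]\pm[\partial\rho]$. So each $\tau_j$ is nonseparating and completes $\lambda,\rho$ to a triple. This class is not carried by either side of $s$, so $\partial\tau_0$ meets $s$ essentially. Hence the $\tau_j$ are pairwise non-isotopic. By Lemma 3.2 and (4), we can choose $j$ so that $K'=K_{\tau_j}$ has $b(K')\ge 2p$.

The exterior of $K'$ is $X$ with a 2-handle attached along $\partial\tau_j$. This curve is freely homotopic to the product of a based loop in $\Sigma_U$ and the loop (2). By (5),
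$$G(K')=\big\langle a,y\ \big|\ w\,(aha^{-1})\,a^{\pm1}\,(aha^{-1})^{-1}\big\rangle$$
for some $w\in B$.

Both $w$ and $aha^{-1}=(aya^{-1})^{p+1}$ lie in $B$. The relation therefore places $a$ in the image of $B$. Thus $y$, $aya^{-1}$ and $a^{-1}ya$ generate $G(K')$.

Finally, $K'$ is prime because its group has two generators [No]. This proves Proposition 3.1 and Theorem A. ∎

## 4. Proof of Theorem C

We use a satellite whose group is generated by conjugates of the meridian of its *companion*. The pattern is modelled on the dualizable patterns of Brakes, Gompf–Miyazaki and Miller–Piccirillo (see [MP]). We need none of their results.

Put $\omega=2p+1$ and $r=\omega+1$. Define a tangle $\Theta$, with $\omega$ endpoints at the bottom and $\omega$ at the top, by stacking the following pieces:

1. a cup to the left of $\omega$ vertical strands;
2. the pure braid $\beta=(\sigma_2\cdots\sigma_r)(\sigma_r\cdots\sigma_2)$;
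3. the pure braid $\beta'=(\sigma_{r-1}\cdots\sigma_1)(\sigma_1\cdots\sigma_{r-1})$;
4. a cap joining strands $r$ and $r+1$.

Close $\Theta$ in a solid torus. The closure joins middle strand $i$ to middle strand $i+2$, while the cup and cap join the odd strands to the even ones. So the closure is a knot.

Let $J$ be the standard $\omega$-crossing diagram of the $(2,\omega)$ torus knot. Let $R$ be the satellite of $J$ with this pattern and the blackboard framing.

**Lemma 4.1.** *The group $G(R)$ has rank at most $4$. It has a list of generators admitting an itinerary of length $O(p^2)$.*

**Proof.** Let $m$ and $\lambda$ be the meridian and blackboard longitude of the companion. Then
$$G(J)=\langle m,\bar m\mid (m\bar m)^pm=\bar m(m\bar m)^p\rangle,\qquad \lambda^{\pm1}=(m\bar m)^\omega m^{-\omega}. \tag{6}$$

Label $\Theta$ by its own meridians in $G(R)$. Let $g_1,\dots,g_\omega$ be the bottom labels and $g'_1,\dots,g'_\omega$ the top labels. Let $u_1,\dots,u_{r+1}$ be the labels between $\beta$ and $\beta'$. Each of these tuples has product $m$. For a suitable orientation of $\lambda$, the closure gives $g_i=\lambda g_i'\lambda^{-1}$.

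Applying the labelling rules to the cup and $\beta$ gives
$$u_2=m^{-1}u_1^{-1}m,\qquad u_{i+2}=u_2^{-1}g_iu_2\quad(1\le i\le\omega). \tag{7}$$
Applying them to $\beta'$ and the cap gives
$$u_r=m\,u_{r+1}^{-1}m^{-1},\qquad g_i'=u_r^{-1}u_iu_r\quad(1\le i\le\omega). \tag{8}$$
Consequently
$$u_{i+2}=t\,u_i\,t^{-1},\qquad\text{where } t=u_2^{-1}\lambda u_r^{-1}. \tag{9}$$
The group $G(R)$ is generated by $G(J)$ and the $u_i$. So it is generated by the four elements $m,\bar m,u_1,t$.

Define
$$m_j=t^jmt^{-j},\qquad m_j'=t^j(u_1mu_1^{-1})t^{-j},\qquad f_j=(m_j')^{-1}m_j .$$
By (7) and (9), $u_{2j+1}u_{2j+2}=f_j$ for $0\le j\le p$, and $u_{r+1}=t^{p+1}u_1t^{-p-1}$. The relation $m=u_1\cdots u_{r+1}$ now gives
$$u_{r+1}=(f_0f_1\cdots f_p)^{-1}m_0,\qquad u_1=(f_{-p-1}f_{-p}\cdots f_{-1})^{-1}m_{-p-1}. \tag{10}$$

Consider the list
$$m_{-p-1},\,m'_{-p-1},\ m_{-p},\,m'_{-p},\ \dots,\ m_p,\,m'_p,$$
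with $\bar m$ inserted next to $m_0$. It has $4p+5$ entries. Define the *cost* of a word in this list to be its number of letters plus the sum of the distances in the list between consecutive letters. Under concatenation, costs add up to an error of at most $4p+5$.

By (6) and (10), the elements $(m\bar m)^p$, $\lambda$, $u_1$ and $u_{r+1}$ have words of cost $O(p)$. By (7)–(9), so do $u_2$, $u_r$ and $t$. In particular, the list generates $G(R)$.

Form a tree on the list by joining $m_j$ to $m_{j+1}$, joining $m'_j$ to $m'_{j+1}$, and joining $m_0$ to both $m_0'$ and $\bar m$. The ends of each edge are conjugate by $t$, $u_1$ or $(m\bar m)^p$, hence by a word of cost $O(p)$. Walk around this tree, using each edge at most twice and stopping once at each vertex. This gives an itinerary of length $O(p^2)$. ∎

**Lemma 4.2.** *For large $p$, the Jones polynomial of $R$ has span at least $\omega^3/2$.*

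**Proof.** We use the Kauffman bracket with value $1$ on the empty diagram and loop value $\delta=-A^2-A^{-2}$. Resolving the crossings of $\Theta$ gives
$$\langle R\rangle=\sum_{k=0}^{\omega}c_k(A)\,\langle J^k\rangle, \tag{11}$$
where $J^k$ is the blackboard $k$-parallel of $J$. The tangle $\Theta$ has $4\omega$ crossings, so all exponents in all the $c_k$ are $O(\omega)$ in absolute value. The coefficient $c_\omega$ is the coefficient of the identity tangle in the expansion of $\Theta$. We first show that it is nonzero.

Up to a unit, $\sigma_i=1+qe_i$, where $e_i$ is the cup–cap tangle and $q=A^{\pm2}$. Thus $\delta=-q-q^{-1}$. Work in the span of crossingless tangles with $\omega$ bottom and $\omega+2$ top endpoints, modulo those that join two bottom endpoints. This module has basis $v_1,\dots,v_r$, where $v_i$ has its cup in positions $i,i+1$.

For $v=\sum a_iv_i$, put $\kappa_i(v)=a_{i-1}+\delta a_i+a_{i+1}$, with $a_0=a_{r+1}=0$. Capping $v$ in positions $i,i+1$ gives identity coefficient $\kappa_i(v)$, and
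$$\sigma_i(v)=v+q\,\kappa_i(v)\,v_i .$$

The initial cup is $v_1$. Applying $\sigma_2,\dots,\sigma_k$ in turn takes $v_1$ to $\sum_{i\le k}q^{i-1}v_i$. Put
$$d_i=q^{i-1}-q^{2r+1-i},\qquad D=\sum_{i=1}^r d_iv_i .$$
Then $d_{r+1}=0$ and $d_{i-1}+\delta d_i+d_{i+1}=0$. In the second half of $\beta$, the crossing $\sigma_i$ changes the $i$th coordinate to
$$-q^2q^{i-1}+q(q^{i-2}+d_{i+1})=d_i\qquad(i=r,\dots,2).$$
So $\beta$ takes $v_1$ to $D+q^{2r}v_1$.

The crossings $\sigma_i$ with $i\ge3$ fix $v_1$. The crossings $\sigma_2,\sigma_1,\sigma_1,\sigma_2$ take it successively to
$$v_1+qv_2,\quad qv_2,\quad q^2v_1+qv_2,\quad q^2v_1.$$
So $\beta'$ takes $v_1$ to $q^2v_1$, on which $\kappa_r$ vanishes.

We have $\kappa_i(D)=0$ for $i\ge2$, and $q\kappa_1(D)=-qd_0=-(1-q^{2r+2})$. Hence $\beta'$ takes $D$ to
$$D-(1-q^2)(1-q^{2r+2})\sum_{i\le r-1}q^{i-1}v_i .$$
Applying $\kappa_r$, we find that, up to a unit,
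$$c_\omega=(1-q^2)(1-q^{2r+2})\ne0 .$$

The diagram $J$ is reduced and alternating. Its two extreme states have $s_+$ and $s_-$ circles, where $\{s_+,s_-\}=\{2,\omega\}$. All its parallels are adequate, so by [Li, Chapter 5] the extreme degrees of $\langle J^k\rangle$ are
$$\omega k^2+2ks_+\qquad\text{and}\qquad-\omega k^2-2ks_- .$$

Passing from $k=\omega$ to a smaller $k$ moves each extreme inward by at least $\omega(2\omega-1)$. The factors $c_k$ shift degrees by only $O(\omega)$. So for large $p$, both extreme terms of (11) come from $k=\omega$, and
$$\operatorname{span}\langle R\rangle\ge 2\omega^3+2\omega(\omega+2).$$
The lemma follows, since $\operatorname{span}\langle R\rangle=4\operatorname{span}V_R+4$, where $V_R$ is the Jones polynomial. ∎

**Proof of Theorem C.** Lemma 4.1 and Proposition 2.1 give a prime knot $K_p\ge R$ with $c(K_p)=O(p^2)$.

By Weidmann [We], the group of a connected sum of $k$ nontrivial knots has rank at least $k+1$. So $R$ has at most three prime summands. The span of the Jones polynomial is additive under connected sum, and it is a lower bound for the crossing number by the Kauffman–Murasugi–Thistlethwaite theorem [Li, Chapter 5]. Hence some prime summand $K_p'$ of $R$ satisfies
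$$c(K_p')\ge\omega^3/6\ge p^3 .$$
The group of a connected sum maps onto the group of each summand, so $K_p\ge R\ge K_p'$. ∎

## 5. Proof of Theorem D

We use the known relation between rectangular diagrams and closed braid presentations of doubled knots, due to Rudolph, Birman–Menasco and Nutt (see [Nu]).

Let $n=2p+1$. Stack $n$ horizontal discs, numbered from the bottom. In front of them, attach $n$ vertical half-twisted bands, numbered from the left. Let band $j$ join disc $j$ to disc $j+p$, with indices modulo $n$. Since $p$ and $n$ are coprime, the resulting oriented surface is an annulus $F$. Its boundary is a closed $n$-braid.

The core of $F$ has a rectangular diagram in which vertical segments pass over horizontal ones. Column $j$ runs from row $j$ to row $j+p$, and row $i$ runs from column $i-p$ to column $i$. The crossings are of two kinds.

* An upward column $j\le p+1$ crosses the rightward rows $i\ge p+1$ with $j<i<j+p$.
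* A downward column $j\ge p+2$ crosses the leftward rows $i$ with $j-p-1<i\le p$.

There are $p^2-1$ crossings, all of the same sign. The framing of $F$ differs from the blackboard framing by a bounded amount on each of the $2n$ segments. So its framing $N$ satisfies $|N|\ge p^2-O(p)$.

Add a parallel copy of one band. This plumbs a Hopf band onto $F$ along a spanning arc. The new boundary $K_p$ is an $N$-twisted Whitehead double of the core of $F$. It is still a closed $n$-braid, so $\operatorname{braid}(K_p)\le2p+1$.

The exterior of a satellite admits a degree one map onto the exterior of its pattern knot, and this map induces an epimorphism [BBRoW, §§1.1 and 2.1]. Here the pattern knot $K_p'$ is a twist knot, with even continued fraction $[2N,\pm2]$ up to mirror image.

The 2-bridge knot $[2a_1,\dots,2a_{2k}]$, with all $a_i\neq0$, has braid index $\sum|a_i|+1$ minus the number of sign changes [ST, §2]. Thus
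$$\operatorname{braid}(K_p')\ge|N|+1\ge p^2-O(p).$$
For large $p$ both knots have genus one, so both are prime. ∎
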